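\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\eref}[1]{(\ref{e.#1})}
\newcommand{\tref}[1]{Theorem \ref{t.#1}}
\newcommand{\lref}[1]{Lemma \ref{l.#1}}
\newcommand{\sref}[1]{Section \ref{s.#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Homogenization of pinned free boundaries in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-phase Bernoulli problem in a periodic medium. We prove that the solutions reached by advancing and receding the free boundary converge as the period tends to zero. This holds in every dimension, for every positive continuous periodic coefficient, and without convexity. For general data we exclude the countably many boundary heights at which the limit jumps, and for star-shaped data there are no exceptions. The proof compares the problem at two unrelated scales. It uses neither correctors nor a comparison principle for a limiting equation.
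\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

This paper concerns the limit $\ep \to 0$ of the free boundary problem
\begin{equation}\label{e.fb}
\begin{cases}
\Delta u = 0 & \mbox{in } \{u>0\} \\
|\nabla u| = Q(x/\ep) & \mbox{on } \partial\{u>0\},
\end{cases}
\end{equation}
where $d \geq 2$ and $Q : \R^d \to (0,\infty)$ is continuous and $\Z^d$-periodic. This is a model for the contact line of a droplet on a patterned surface. The pattern pins the free boundary, so the same data can admit many solutions. Experiments such as \cite{RAEW} select a solution by moving the contact line slowly, and the basic question is whether the selected solution has a macroscopic shape.

Feldman and Smart \cite{FS} answered this question for an exactly solvable lattice analogue of \eref{fb}, when the data is convex or when $d=2$ and the data is strongly star-shaped. We answer it for \eref{fb} itself, with no restriction on the dimension or the medium and with no convexity.

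\subsection{Advancing and receding solutions}

Let $K \subseteq \R^d$ be a non-empty compact set that is inner regular, meaning a union of closed balls of a common positive radius. We prescribe the height of the droplet on $K$ and move it through a list of values $t = (t_1,\dots,t_m) \in (0,\infty)^m$. Starting from $t_0=0$ and $u_0=0$, define non-negative functions $u_j \in C(\R^d)$ as follows.
\begin{itemize}
\item If $t_j \geq t_{j-1}$, then $u_j$ is the least supersolution of \eref{fb} in $\R^d \setminus K$ with $u_j \geq u_{j-1}$ in $\R^d$ and $u_j \geq t_j$ on $K$.
\item If $t_j < t_{j-1}$, then $u_j$ is the greatest subsolution of \eref{fb} in $\R^d \setminus K$ with $u_j \leq \min\{u_{j-1},t_j\}$ in $\R^d$.
\end{itemize}
We write $u^\ep[t] = u_m$. This is the obstacle formulation of quasi-static motion used by Feldman, Kim, and Po\v{z}\'ar \cite{FKP}. For $m=1$ it gives the least supersolution of the exterior problem, which is the object studied in \cite{CL,FS}. For $m=2$ and $t_1$ large it gives the greatest compactly supported subsolution with height $t_2$. Longer lists describe hysteresis loops.

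\subsection{Main results}

Our first result is that all of these solutions homogenize.

\begin{theorem}\label{t.main}
For every $Q$, $K$, and $t$ as above, there is a countable set $\Lambda \subseteq (0,\infty)$ with the following property. If $\lambda \notin \Lambda$, then $u^\ep[\lambda t]$ converges uniformly as $\ep \to 0$ to a Lipschitz function $u_\lambda$, and $\supp u^\ep[\lambda t] \to \supp u_\lambda$ in the Hausdorff metric. If $K$ is star-shaped about the origin, then $\Lambda$ is empty.
\end{theorem}

Convergence along subsequences follows from a Lipschitz estimate. The content of the theorem is that the whole family converges. The set $\Lambda$ consists of the values at which the macroscopic shape jumps as a function of $\lambda$. Such jumps occur even for constant $Q$, for example when components merge.

Our second result says that the medium has a well-defined class of effective supersolutions. For $U \subseteq \R^d$ open, let $\mathcal S(U)$ be the set of functions that are, on every open $U' \Subset U$, uniform limits of supersolutions of \eref{fb} along \emph{some} sequence $\ep_n \to 0$.

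\begin{theorem}\label{t.class}
If $u \in \mathcal S(U)$ and $U' \Subset U$ is open, then there are supersolutions $v^\ep \leq u$ of \eref{fb} in $U'$, one for \emph{every} $\ep>0$, with $v^\ep \to u$ uniformly as $\ep \to 0$. When $m=1$, the limit $u_\lambda$ in \tref{main} is the least element of $\mathcal S(\R^d)$ that is at least $\lambda t_1$ on $K$.
\end{theorem}

It follows that $\mathcal S(\R^d)$ is closed under minima, as well as under translations and the dilations $u \mapsto r^{-1}u(r\,\cdot)$. This class takes the place of the homogenized equation. A counterpart for subsolutions is \tref{subrecovery}.

\subsection{The pinning interval}

Caffarelli and Lee \cite{CL} and Kim \cite{K} showed that subsequential limits of solutions of \eref{fb} satisfy, in a viscosity sense,
\begin{equation}\label{e.pinning}
Q_*(\nu) \leq |\nabla u| \leq Q^*(\nu) \quad \mbox{on } \partial\{u>0\}.
\end{equation}
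Here $\nu$ is the inner normal and the endpoints are the extreme slopes of plane-like solutions. The endpoints can be discontinuous, which produces facets \cite{CL,FS} and obstructs the usual uniqueness arguments. Feldman \cite{F} studied their continuity in the plane and proved convergence of the least supersolutions of \eref{fb} in a convex setting. The underlying convex comparison principle comes from \cite{FS} and was reproved by Feldman and Po\v{z}\'ar \cite{FP}. Feldman and Huang \cite{FH} homogenized a related Neumann problem whose pinning interval is explicit. As far as we know, all earlier convergence theorems for the extremal solutions of \eref{fb} in a general medium assume convexity.

We do not prove that $\mathcal S$ is characterized by the upper bound in \eref{pinning}. This is closely tied to a conjecture of \cite{F} on the continuous part of the pinning interval, which we leave open. We also obtain no rate of convergence.

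\subsection{A game on the lattice}

In a general monotone periodic model, plane-like solutions do not determine which shapes are pinned. Call $X \subseteq \Z^2 \times \{1,2\}$ stable if a token can stay in $X$ forever, where the legal moves are
\[
(x,1) \to (x-e_1,1) \mbox{ or } (x+e_2,2), \qquad (x,2) \to (x+e_1,2) \mbox{ or } (x+e_2,1).
\]
Every half plane is within bounded distance of a stable set, and yet no finite non-empty set is stable. Phenomena of this kind are known in the theory of multi-dimensional energy games \cite{JLS,CJLS}.

We therefore avoid the cell problem and compare a strict supersolution at one scale directly with a least supersolution at another. We encode each function by a subset of $\Z^d \times F$, with $F$ finite. Periodicity lets us copy pieces of the first function into the second. Minimality then gives a ranking such that, from any pair of sites with matching states and suitable slopes, a common lattice step leads to a matching pair of lower rank. If the scales were equal, iterating would give a contradiction. Since they are not, a common step changes the macroscopic distance between the two sites, and the pair can drift apart. We control this drift by an induction on rational subspaces.

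Several ingredients have precedents. Our flags of subspaces are related to the limit half spaces of \cite{FS} and the perfect half spaces of \cite{JLS,CJLS}. Bending local solutions in order to glue them is used for plane-like solutions in \cite{F}. Doubling variables and inf and sup convolution are standard \cite{CIL,CS}. The main new ingredient is \tref{stuck}.

\subsection{Outline}

\sref{lattice} proves the combinatorial theorem and does not involve \eref{fb}. \sref{viscosity} constructs extremal solutions and regularizes subsolutions and supersolutions. \sref{comparison} combines these into a comparison principle between two scales, from which \sref{scaling} deduces the main results.

\section{Lattice Systems at Two Scales}\label{s.lattice}

\subsection{Stuck pairs}

In this section and in \sref{comparison}, objects depend on a suppressed index $n$ unless they are called \emph{fixed}. To avoid repeated extraction of subsequences, we take limits along a non-principal ultrafilter, and we say that an assertion holds if it holds for a set of $n$ in the ultrafilter. Thus bounded sequences converge and sequences in a fixed finite set are constant. We use two forms of the diagonal argument.
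\begin{enumerate}
\item[(D1)] Given sets $A_n \subseteq \R^N$, the limits of sequences $a_n \in A_n$ form a closed set.
\item[(D2)] An assertion that holds for every fixed integer $C \geq 1$ also holds for some $C = C_n \to \infty$, which may be taken to grow as slowly as we wish.
\end{enumerate}

\begin{definition}
A \emph{system} consists of a fixed Euclidean space $V_0$, a fixed lattice $\Gamma$ spanning $V_0$, a fixed finite set $F$ of states, a fixed range $R_0$, scales $h^\pm \to \infty$, finite sets $X^\pm \subseteq B_{Ch^\pm} \times F$ with $C$ fixed, and a real function called the rank on one of the two sets $X^\pm$.

A \emph{pair} is a triple $(x^+,x^-,i)$ with $(x^\pm,i) \in X^\pm$. It inherits the rank of its ranked element. Its \emph{positions} are $p^\pm = \lim x^\pm/h^\pm$ and its \emph{gap} is $p^- - p^+$. Its \emph{neighbors} are the pairs $(x^+ + c,x^- + c,j)$ with $c \in \Gamma$ and $|c| \leq R_0$. It is \emph{stuck} if no neighbor has smaller rank.
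\end{definition}

No relation between $h^+$ and $h^-$ is assumed. A subspace $V \subseteq V_0$ is rational if it is spanned by $V \cap \Gamma$. For such $V$ and $\mu \in V$, let
\[
V(\mu) = \operatorname{span}\{q \in V \cap \Gamma : \mu \cdot q = 0\}.
\]

\begin{theorem}\label{t.stuck}
Fix $A,\eta>0$ and a unit vector $\nu \in V_0$, and let $\pi$ be the orthogonal projection onto $V_0(\nu)^\perp$. Suppose that $y_0$ is the gap of a pair and that every gap $y \in B_\eta(y_0)$ satisfies
\begin{equation}\label{e.cylinder}
\nu \cdot (y-y_0) + A|\pi(y-y_0)|^2 \geq 0.
\end{equation}
Then there are a stuck pair $(x^+,x^-,i)$ with gap in $(y_0 + V_0(\nu)) \cap B_\eta(y_0)$ and unit vectors $\nu^\pm \to \nu$ with the following property. Let
\begin{equation}\label{e.balls}
B^\pm(r,a) = B_{rh^\pm + a}(x^\pm \pm r h^\pm \nu^\pm).
\end{equation}
If $r>0$ is small and fixed, $a^\pm \in \R$ are fixed, and some pair $(\tilde x^+,\tilde x^-,j)$ has $\tilde x^\pm \in B^\pm(r,a^\pm)$, then $a^+ + a^- \geq -1$.
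\end{theorem}

\subsection{Cylindrical test functions}

We first show that one can always touch with a test function that is constant in the lattice directions orthogonal to its gradient.

\begin{lemma}\label{l.contact}
Let $B$ be an open ball in a rational subspace $V$, and let $P : B \to [0,\infty]$ be lower semicontinuous and not identically infinite. There are $y_0 \in B$, $\mu \in V$, and $A>0$ such that $P(y_0)<\infty$ and
\[
P(y) + \mu \cdot (y-y_0) + A|\pi(y-y_0)|^2 \geq P(y_0) \quad \mbox{for } y \mbox{ near } y_0,
\]
where $\pi$ is the orthogonal projection onto $V \cap V(\mu)^\perp$. If the range of $P$ is $\{0,\infty\}$, then we may take $\mu \neq 0$.
\end{lemma}

\begin{proof}
Choose $y_1$, $r$, and $A$ with $B_{4r}(y_1) \subseteq B$ and $P(y_1) < Ar^2$, and let $O = B_r(y_1)$. If the range is $\{0,\infty\}$, take $y_1 \in \partial\{P=0\}$ and remove $\{P=0\}$ from $O$. For $\xi \in O$, the infimum
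\[
M(\xi) = \inf_{y \in B} \{P(y) + A|y-\xi|^2\}
\]
is at most $2Ar^2$, and so it is attained in $\overline B_{3r}(y_1)$. Since $M$ is semiconcave, its points of differentiability form a dense $G_\delta$ set $O' \subseteq O$ of full measure, on which $\nabla M$ is continuous. For $q \in V \cap \Gamma$, the set $\{\nabla M \cdot q = 0\}$ is closed in $O'$, so its relative boundary is nowhere dense. By Baire's theorem, some $\xi \in O'$ avoids all of these boundaries. Let $y_0$ be a minimizer for $\xi$ and put $\mu = 2A(y_0-\xi) = -\nabla M(\xi)$. In the two-valued case, $y_0 \neq \xi$.

If $q \in V \cap \Gamma$ is orthogonal to $\mu$, then $\nabla M \cdot q = 0$ almost everywhere near $\xi$. Hence $M(\xi+e) = M(\xi)$ for small $e \in V(\mu)$. Taking $e = (1-\pi)(y-y_0)$ gives
\[
P(y) + A|y_0 - \xi + \pi(y-y_0)|^2 \geq P(y_0) + A|y_0-\xi|^2.
\]
Expand the square and use $\pi\mu = \mu$.
\end{proof}

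We split such a test function between the two scales. If $\chi^\pm(p) = \mp\mu \cdot p + 3A|\pi p|^2$ and $y = p^- - p^+$, then
\begin{equation}\label{e.split}
\chi^+(p^+) + \chi^-(p^-) \geq \mu \cdot y + A|\pi y|^2 + A(|\pi p^+|^2 + |\pi p^-|^2).
\end{equation}

\subsection{Frames}

Our induction stores a list of these test functions, each of lower order than the one before.

\begin{definition}
Let $k \geq 0$ and fix $\eta>0$. For $1 \leq j \leq k$, fix $A_j>0$ and $\mu_j \in V_{j-1} \setminus \{0\}$, where $V_j = V_{j-1}(\mu_j)$, and let $a_j^\pm \to 0$. Let $\pi_j$ be the orthogonal projection onto $V_{j-1} \cap V_j^\perp$. Starting from $G^\pm_{k+1}=0$, define
\[
\chi_j^\pm(p) = \mp\mu_j \cdot p + 3A_j|\pi_j p|^2, \qquad G_j^\pm = \chi_j^\pm + a_j^\pm + (G_{j+1}^\pm)_+^2,
\]
and $g^\pm(x) = h^\pm G_1^\pm(x/h^\pm)$. A pair is \emph{admissible} if its gap lies in $B_\eta$ and both $g^\pm(x^\pm)$ are bounded above. These data form a \emph{frame} of length $k$ if
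\begin{enumerate}
\item[(F1)] there is an admissible pair, and
\item[(F2)] every admissible pair has $p^\pm \in V_k$.
\end{enumerate}
The frame is \emph{free} if no admissible pair is stuck. It is \emph{grounded} if $k \geq 1$ and every admissible pair has $g^\pm(x^\pm) \geq 0$.
\end{definition}

By (F2), every $G_j^\pm(x^\pm/h^\pm)$ tends to zero at an admissible pair. For $k \geq 1$, this gives
\begin{equation}\label{e.gradient}
g^\pm(x^\pm) = o(h^\pm) \quad \mbox{and} \quad \nabla g^\pm(x^\pm + z) \to \mp\mu_1 \quad \mbox{for bounded } z.
\end{equation}

We modify frames in three ways. When $k \geq 1$, we can add numbers $o(h^\pm)$ to $g^\pm$. We can append a vector $\mu_{k+1}$. Finally, we can \emph{recenter} at an admissible pair with positions $p^\pm$ and gap $y$. This means translating $X^\pm$ by $-h^\pm p^\pm$ and replacing $\eta$ by any $\eta'>0$ with $B_{\eta'}(y) \subseteq B_\eta$. Since $g^\pm$ is constant along $V_k$, recentering gives a frame and preserves both freeness and groundedness. A \emph{refinement} of a frame is the result of finitely many modifications, each of which gives a frame and preserves freeness.

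\begin{lemma}\label{l.append}
Suppose a frame of length $k$ has an admissible pair with $p^\pm=0$. Fix $\mu_{k+1} \in V_k \setminus \{0\}$ and $A_{k+1}>0$, and call a pair \emph{low} if both $\chi^\pm_{k+1}(p^\pm) \leq 0$. If every low admissible pair has $p^\pm \in V_{k+1}$, then we can append $\mu_{k+1}$ to obtain a frame whose admissible pairs are low admissible pairs of the old frame.
\end{lemma}

\begin{proof}
Let $x_*^\pm$ be the given pair and put $a^\pm_{k+1} = -\chi^\pm_{k+1}(x_*^\pm/h^\pm)$. The value of $g^\pm$ at $x_*^\pm$ is unchanged, which gives (F1). If $k \geq 1$, the new $g^\pm$ is at least the old one. If $k=0$, old admissibility constrains only the gap. In both cases a new admissible pair is admissible for the old frame. By the old (F2), the new $G_1^\pm(x^\pm/h^\pm)$ tends to $(\chi^\pm_{k+1}(p^\pm))_+^{2^k}$ if $k \geq 1$, and to $\chi_1^\pm(p^\pm)$ if $k=0$. This limit is non-positive, so the pair is low, and (F2) follows.
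\end{proof}

\begin{lemma}\label{l.wall}
If the gaps of admissible pairs are not dense in $V_k \cap B_\eta$, then the frame has a refinement of length $k+1$.
\end{lemma}

\begin{proof}
Let $S \subseteq V_k \times V_k$ be the closure of the set of positions of admissible pairs. We first arrange that every point of $S$ with gap in $B_\eta$ is attained. For $k=0$, this is (D1).

Let $k \geq 1$. For fixed $C$, every pair with $g^\pm(x^\pm) \leq C$ and $|x^-/h^- - x^+/h^+| \leq \eta - 1/C$ has $(x^+/h^+,x^-/h^-)$ within $1/C$ of $S$. If the frame is free, no such pair is stuck. By (D2), these assertions hold for some $C \to \infty$ with $C = o(h^\pm)$. Subtract $C/2$ from both $g^\pm$. The new admissible pairs have positions in $S$, and none is stuck if the old frame was free, so this is a refinement. By (D1), the positions of the pairs on which both new $g^\pm$ are non-positive form a closed set, and this set contains $S$.

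The gaps of admissible pairs now form a non-empty, proper, relatively closed subset of $V_k \cap B_\eta$. Apply \lref{contact} to the function that is $0$ on this set and $\infty$ elsewhere. Recenter, with a small radius, at an admissible pair with gap $y_0$, and let $\mu_{k+1}=\mu$ and $A_{k+1}=A$. By \eref{split}, low admissible pairs have $\pi p^\pm=0$. Thus \lref{append} applies.
\end{proof}

\begin{lemma}\label{l.ground}
Every frame of positive length has a grounded refinement.
\end{lemma}

\begin{proof}
Lengths are at most $\dim V_0$, so we may pass to a refinement of maximal length. By \lref{wall}, this frame and each of its refinements has admissible pairs with arbitrarily small gap.

Let $S_i$ be the set of limits of $x/h^+$ over $(x,i) \in X^+$ with $g^+(x)$ bounded above, and put
\[
b = \min\{g^-(x) : (x,i) \in X^- \mbox{ and } \dist(x/h^-,S_i) \leq \eta/2\}.
\]
Every admissible pair with gap in $B_{\eta/2}$ has $g^-(x^-) \geq b$. In particular, $b$ is bounded above. It follows that a minimizer belongs to an admissible pair, and $b = o(h^-)$ by \eref{gradient}. Subtract $b$ from $g^-$. This creates no new admissible pairs and keeps the one just found, so it is a refinement. Now $g^-(x^-) \geq 0$ for admissible pairs with gap in $B_{\eta/2}$.

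Repeat the argument with the signs exchanged. This again creates no admissible pairs, so the bound on $g^-$ persists. Finally, halve $\eta$.
\end{proof}

\subsection{Reduction of dimension}

Call an admissible pair of a grounded frame \emph{extremal} if its positions have a fixed neighborhood in which no admissible pair improves its value of $\lim (g^+(x^+) + g^-(x^-))$ by more than $1$.

The next lemma is the heart of the argument. At optimal pairs, only finitely many microscopic heights in the direction $\mu_1$ occur. We absorb these heights into the state, which removes a dimension.

\begin{lemma}\label{l.descent}
If no extremal pair of a grounded frame is stuck, then some system on $V_1$ has a free frame.
\end{lemma}

\begin{proof}
Step 1. We select a class of optimal pairs. For $y \in V_k \cap B_\eta$, let $P(y)$ be the infimum of $\lim(g^+(x^+)+g^-(x^-))$ over admissible pairs with gap $y$. By groundedness and (D1), $P$ is non-negative and lower semicontinuous, and the infimum is attained when it is finite. Apply \lref{contact} to obtain $y_0$, $A$, and a possibly zero $\mu \in V_k$. Recenter, with a small radius, at a pair $(x_*^+,x_*^-,i_*)$ attaining $P(y_0)$. With $\chi^\pm$ as in \eref{split}, define for admissible pairs
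\[
f^\pm(x^\pm) = \lim\big(g^\pm(x^\pm) - g^\pm(x_*^\pm)\big) + \chi^\pm(p^\pm).
\]
These numbers are finite, and \eref{split} gives
\begin{equation}\label{e.tight}
f^+(x^+) + f^-(x^-) \geq A(|\pi p^+|^2 + |\pi p^-|^2).
\end{equation}
Call an admissible pair \emph{tight with value $t$} if its gap lies in $B_{\eta/2}$ and $f^\pm(x^\pm) = \pm t$. Since $\chi^\pm$ is continuous, tight pairs are extremal for the original frame, and so they are not stuck. By \eref{gradient}, if a tight pair has value $t$, then a neighbor with step $c$ is tight with value $t - \mu_1 \cdot c$.

Step 2. We show that tight pairs have finitely many values. Let $(x^+,x^-,i)$ and $(\tilde x^+,\tilde x^-,i)$ be tight with values $t$ and $\tilde t$, and suppose $|p^+ - \tilde p^+| < \eta/2$. Then $(x^+,\tilde x^-,i)$ and $(\tilde x^+,x^-,i)$ are admissible pairs. Applying \eref{tight} to both gives $t = \tilde t$. The claim follows, since $F$ is finite and the positions are bounded.

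Step 3. We define the new system. Let $T$ be the finite set of values of tight pairs that lie in $\mu_1 \cdot \Gamma$. For $t \in T$, fix $q_t \in \Gamma$ with $-\mu_1 \cdot q_t = t$, taking $q_0=0$. The new system has space $V_1$, lattice $\Gamma \cap V_1$, states $F \times T$, the same scales, and sets
\[
\hat X^\pm = \{(z,(i,t)) : z \in V_1 \mbox{ and } (\pi_1 x_*^\pm + q_t + z,i) \in X^\pm\}.
\]
Its range is $R_0 + 2\max_T|q_t|$. Each new element or pair lifts to an old one, whose rank it inherits. The lift has the same positions, because $x_*^\pm = o(h^\pm)$. Let
\[
\delta^\pm = (G_2^\pm(x_*^\pm/h^\pm))_+ \to 0.
\]
We equip the new system with the radius $\eta/2$, the vectors $\mu_2,\dots,\mu_k$, and the leading function $G_2^\pm - \delta^\pm$. For $k=1$ this function is zero, as required for length $0$. The pair $x_*^\pm$ is the lift of a new admissible pair with state $(i_*,0)$ and zero positions, so (F1) holds.

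Let $(z^+,z^-,(i,t))$ be a new admissible pair, with lift $(x^+,x^-,i)$. The function $G_2^\pm$ is locally Lipschitz, uniformly in $n$, and depends only on the projection onto $V_1$. Hence $(G_2^\pm(x^\pm/h^\pm))_+ \leq \delta^\pm + C/h^\pm$ for a fixed $C$. Also $\pi_1 x^\pm = \pi_1 x_*^\pm + \pi_1 q_t$. Therefore
\begin{equation}\label{e.lift}
\begin{aligned}
g^\pm(x^\pm) - g^\pm(x_*^\pm) &\leq \mp\mu_1 \cdot q_t + o(1) + h^\pm\big((\delta^\pm + C/h^\pm)^2 - (\delta^\pm)^2\big) \\
&= \pm t + o(1).
\end{aligned}
\end{equation}
Thus the lift is admissible, and (F2) holds for the new frame.

Step 4. Suppose in addition that both $\chi^\pm(p^\pm) \leq 0$. Then \eref{lift} gives $f^\pm(x^\pm) \leq \pm t$. By \eref{tight}, the lift is tight with value $t$ and $\pi p^\pm=0$. By step 1, it has a neighbor of smaller rank, with some step $c$ and state $j$. This neighbor is tight with value $t' = t - \mu_1 \cdot c \in T$. The lattice vector $\hat c = q_t + c - q_{t'}$ is orthogonal to $\mu_1$, so it lies in $V_1$. The neighbor is therefore the lift of $(z^+ + \hat c, z^- + \hat c,(j,t'))$, and our new pair is not stuck.

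If $\mu=0$, then $\pi=0$ and $\chi^\pm=0$, so the new frame is free. If $\mu \neq 0$, then \lref{append} lets us append $\mu$, and the result is free.
\end{proof}

\begin{lemma}\label{l.nofree}
No system has a free frame.
\end{lemma}

\begin{proof}
Take a counterexample with $\dim V_0$ minimal. By Lemmas \ref{l.ground} and \ref{l.descent}, there is no free frame of positive length in this dimension. So the length is $0$. Fix $0<r<\eta$ such that some gap lies in $B_r$. Among the pairs with $|x^-/h^- - x^+/h^+| \leq r$, choose one of least rank $\rho$. It is admissible, so it has a neighbor of smaller rank. By the choice of $\rho$, the gap of this neighbor has length exactly $r$. In particular, $V_0 \neq \{0\}$.

Delete all elements of rank at least $\rho$. The frame is still free and still has an admissible pair, but now no gap lies in $B_r$. \lref{wall} gives a free frame of length $1$, which is a contradiction.
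\end{proof}

\begin{proof}[Proof of \tref{stuck}]
Translate $X^\pm$ so that a pair with gap $y_0$ has zero positions. By \eref{cylinder}, \eref{split}, and \lref{append} with $k=0$, there is a frame of length $1$ with radius $\eta$ and $\mu_1=\nu$. Pass to a grounded refinement. By Lemmas \ref{l.descent} and \ref{l.nofree}, it has a stuck extremal pair $(x^+,x^-,i)$. Recentering translates along $V_1 = V_0(\nu)$ and shrinks the ball of allowed gaps. Hence the gap of this pair, in the original coordinates, lies in $(y_0+V_0(\nu)) \cap B_\eta(y_0)$.

Write $\nabla g^\pm(x^\pm) = \mp\beta^\pm\nu^\pm$ with $\beta^\pm>0$ and $|\nu^\pm|=1$. By \eref{gradient}, $\beta^\pm \to 1$ and $\nu^\pm \to \nu$. The functions $G_1^\pm$ are locally $C^{1,1}$, uniformly in $n$. So, for small fixed $r$ and $x^\pm + z \in B^\pm(r,a^\pm)$,
\[
g^\pm(x^\pm+z) - g^\pm(x^\pm) \leq \beta^\pm\Big(\mp\nu^\pm \cdot z + \frac{|z|^2}{2rh^\pm}\Big) \leq a^\pm + o(1).
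\]
A pair in these two balls has positions within $2r$ of $p^\pm$, and so it is admissible when $r$ is small. Extremality gives $a^+ + a^- \geq -1$.
\end{proof}

\section{Viscosity Solutions}\label{s.viscosity}

\subsection{Basic notions}

We use the following form of the usual definitions; see \cite{CS,AFS}. Solutions are non-negative and continuous unless we say otherwise.

\begin{definition}
A function $u$ is a \emph{supersolution} of \eref{fb} in an open set if it is superharmonic in $\{u>0\}$, and $|\nabla\varphi(x)| \leq Q(x/\ep)$ whenever $\varphi$ is smooth, $\varphi \leq u$ near $x$, and $\varphi(x)=u(x)=0$. It is a \emph{subsolution} if it is subharmonic, and $|\nabla\varphi(x)| \geq Q(x/\ep)$ whenever $x \in \partial\{u>0\}$, $\varphi$ is smooth, $u \leq \varphi_+$ near $x$, $\varphi(x)=0$, and $\nabla\varphi(x) \neq 0$.
\end{definition}

Supersolutions are closed under finite minima and subsolutions under finite maxima. Let $\Phi(r) = \int_1^r s^{1-d}\,ds$.

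\begin{lemma}\label{l.spheres}
\textup{(i)} Let $u$ be a supersolution near $\overline B_{r_0}(x)$ that is positive in $B_{r_0}(x)$. Then $m(r) = \min_{\overline B_r(x)} u$ is a concave function of $\Phi(r)$ for $0<r \leq r_0$. If $u$ vanishes at $z \in \partial B_{r_0}(x)$, then $m(r) \leq Q(z/\ep)r_0^{d-1}(\Phi(r_0)-\Phi(r))$.

\textup{(ii)} Let $u$ be a subsolution in $B_{r_1}(x)$. Then $M(r) = \max_{\overline B_r(x)} u$ is a convex function of $\Phi(r)$ for $0<r<r_1$. If $r_0 = \dist(x,\supp u)>0$ is attained at $z$, then $M(r) \geq Q(z/\ep)r_0^{d-1}(\Phi(r)-\Phi(r_0))$ for $r_0<r<r_1$.
\end{lemma}

\begin{proof}
The concavity and convexity are the three spheres theorem. Consider the radial harmonic function that vanishes at radius $r_0$ and equals $m(r)$, respectively $M(r)$, at radius $r$. By the maximum principle, it is an allowed test function at $z$.
\end{proof}

\subsection{Extremal solutions}

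We need Perron's method with obstacles. The Lipschitz bounds are of the type proved by Alt and Caffarelli \cite{AC}.

\begin{lemma}\label{l.perron}
Let $O$ be open and let $0 \leq \underline f \leq \overline f$ belong to $C_c(\R^d)$.

\textup{(i)} Suppose $\overline f$ vanishes off $O$ and is a supersolution in $O$. Among the continuous $f \geq \underline f$ with these two properties there is a least one $v$, and it is harmonic in $\{v>\underline f\}$. If $O = \R^d$ and $\underline f$ is $L$-Lipschitz, then $v$ is $C_d(L+\max Q)$-Lipschitz.

\textup{(ii)} Suppose $\underline f$ and $\overline f$ are $L$-Lipschitz and equal to $t>0$ on $K$, and that $\overline f \leq t$ is superharmonic in $\{\overline f>0\}$. Suppose $\underline f$ is subharmonic off $K$ and is a subsolution in $O \subseteq \R^d \setminus K$. Among the continuous $0 \leq f \leq \overline f$ with these last two properties there is a greatest one $v$. It is harmonic in $\{v>0\} \setminus K$ and $C_d(L+\max Q)$-Lipschitz.
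\end{lemma}

\begin{proof}
(i) By the usual stability argument, the lower semicontinuous envelope $f_*$ of the infimum of the family satisfies the supersolution conditions in $O$. Let $v$ be the least superharmonic majorant of $\underline f$ in $\Omega = \{f_*>0\}$, extended by zero. It is continuous in $\Omega$ and harmonic in $\{v>\underline f\}$. Since $\underline f \leq v \leq f_*$, it also satisfies the supersolution conditions. It remains to prove continuity on $\partial\Omega$. Off $O$, this follows from $v \leq \overline f$.

Suppose $x \in \Omega$ and $r = \dist(x,\partial\Omega)$ is attained in $O$. Let $\omega = \max_{\overline B_r(x)} \underline f$. Then $\max\{v,\omega\}$ is subharmonic and $v$ is superharmonic in $B_r(x)$. The mean value inequalities, and the proof of \lref{spheres}(i) applied to $f_*$, give
\[
v(x) \leq \omega + \frac{1}{|B_{r/4}|}\int_{B_{r/4}(x)} v \leq \omega + 2^d \min_{\overline B_{r/4}(x)} v \leq \omega + C_d r \max Q.
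\]
This proves continuity. In the Lipschitz case it gives $v \leq L'\dist(\cdot,\{v=0\})$ with $L' = C_d(L+\max Q)$. Then $v(\cdot+e) - v \leq L'|e|$ wherever $v=0$ or $v(\cdot+e) = \underline f(\cdot+e)$. The left side is subharmonic elsewhere, so the bound holds everywhere.

(ii) The family is closed under maxima and under harmonic replacement in closed balls of $\{f>0\} \setminus K$. Its supremum $v$ is therefore harmonic in the open set $\{v>0\} \setminus K$. Let $x$ lie in this set, at distance $r$ from its complement. If the distance is attained in $K$, then $0 \leq t-v(x) \leq Lr$.

Otherwise, we claim $v(x) \leq C_d(L+\max Q)r$. This is clear if $\overline f$ has a zero in $\overline B_{2r}(x)$. If it does not, let $b$ be the positive radial harmonic function in $B_{2r}(x) \setminus \overline B_{r/2}(x)$ that vanishes with slope $\max Q$ on the outer sphere. If the claim fails, then by Harnack's inequality some member $f$ exceeds $b$ on the inner sphere. Replacing $f$ by $\max\{f,b\}$ in the annulus gives a member that is positive at a zero of $v$, which is absurd.

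Interior gradient estimates now give the Lipschitz bound. By Dini's theorem, $v$ is the uniform limit of an increasing sequence of members. Such a limit is a subsolution in $O$; see \cite[Section 2.1]{AFS}.
\end{proof}

Write $K = K_0 + \overline B_{r}$ with $K_0$ compact. Given $t,\ell>0$, consider $t$ times the capacitary potential of $\overline B_r(x)$ in $B_{r+\ell}(x)$, and take the maximum over $x \in K_0$. When $\ell$ is small, depending on $t$, $K$, and $\max Q$, the result is a Lipschitz subsolution off $K$ for every $\ep$. By \lref{spheres}(i), it lies below every supersolution in $\R^d$ that is at least $t$ on $K$. We call it a \emph{collar} of height $t$.

\begin{lemma}\label{l.states}
The function $u^\ep[t]$ exists, equals $t_m$ on $K$, is harmonic in $\{u^\ep[t]>0\} \setminus K$, and is at most $t_m$. Its Lipschitz constant and its support are bounded independently of $\ep$. It is a supersolution in $\R^d$ if $t_m \geq t_{m-1}$. It is non-decreasing in $K$.
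\end{lemma}

\begin{proof}
Use induction on $m$, and let $b$ be a thin collar of height $t_m$. Suppose $t_m \geq t_{m-1}$. If $f$ is a competitor, then $\min\{f,t_m\}$ is a competitor and a supersolution in $\R^d$. So we may apply \lref{perron}(i) with $O=\R^d$, $\underline f = \max\{u_{m-1},b\}$, and a wide radial supersolution $\overline f \leq t_m$. Since $\underline f$ is subharmonic off $K$, so is the least element. If $t_m<t_{m-1}$, apply \lref{perron}(ii) with $O = \R^d \setminus K$, $\underline f = b$, and $\overline f = \min\{u_{m-1},t_m\}$. Monotonicity in $K$ holds because, at each step, one of the two states is a competitor for the other.
\end{proof}

\subsection{Profiles}

In this subsection $\ep=1$. We perturb a solution so that a strict slope inequality holds on all of its low level sets. Write
\[
|\nabla^+ w|(x) = \limsup_{x' \to x} \frac{(w(x')-w(x))_+}{|x'-x|}.
\]

\begin{definition}
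Let $L,\gamma>0$ and $\sigma \in (0,1)$. Let $w \geq 0$ be such that $\log(1+w)$ is locally $L$-Lipschitz in an open set $\Omega$. We call $w$ an \emph{upper profile} in $\Omega$ if it is superharmonic in $\Omega \cap \{w>0\}$ and $|\nabla^+ w| \leq Q-\gamma$ on $\Omega \cap \{0<w<\sigma\}$. We call $w$ a \emph{lower profile} in $\Omega$ if it is subharmonic there, $|\nabla^+ w| \geq Q+\gamma$ on $\Omega \cap \{0<w<\sigma\}$, and each point of $\Omega \cap \{w>0\}$ is within distance $L$ of a closed unit lattice cube on which $w \geq 1$.
\end{definition}

The point of the definition is that profiles can be bent.

\begin{lemma}\label{l.bend}
Let $\omega$ be harmonic in a ball $B \subseteq \Omega$, with $0<\omega<\sigma$ and $|\nabla\omega| \leq \gamma$. If $w$ is an upper (lower) profile in $\Omega$, then $(w-\omega)_+$ is a supersolution (subsolution) in $B$.
\end{lemma}

\begin{proof}
The interior condition is clear. At a free boundary point, $w = \omega \in (0,\sigma)$. A test function from below has $|\nabla\varphi| \leq |\nabla^+ w| + \gamma$ there, and one from above has $|\nabla\varphi| \geq |\nabla^+ w| - \gamma$.
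\end{proof}

\begin{lemma}\label{l.profiles}
Let $\theta \in (0,1)$.

\textup{(i)} There is a $\delta \in (0,1)$ such that, if $u$ is a supersolution in $\Omega + B_2$, then $w(x) = \theta\min_{\overline B_\delta(x)} u$ is an upper profile in $\Omega$.

\textup{(ii)} For $L_0>0$, there is a $C>0$ with the following property. Let $u$ be $L_0$-Lipschitz on $\R^d$, a subsolution off a compact set $K'$, and positive on $K' + B_C$. Then there is a continuous $w \leq \theta^{-1}\max\{\sup u,1\}$ that is a lower profile off $K' + \overline B_C$ and satisfies $\supp u \subseteq \supp w \subseteq \supp u + B_C$.

All constants depend only on $d$, $Q$, $\theta$, and, in \textup{(ii)}, $L_0$.
\end{lemma}

\begin{proof}
Fix $\beta \in (1,2)$ with $\theta\beta^{d-1}<1$. Then fix $\delta,\gamma \in (0,1)$ so that $|z-x| \leq 2\delta$ implies
\[
\theta\beta^{d-1}Q(z) \leq Q(x)-\gamma \quad \mbox{and} \quad \theta^{-1}\beta^{1-d}Q(z) \geq Q(x)+\gamma.
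\]

(i) As a continuous infimum of translates, $w$ is superharmonic where positive. Suppose $w(x)>0$ and $u>0$ in $B_r(x)$, where $\delta<r \leq \beta\delta$. In the notation of \lref{spheres}, $w(x') \leq \theta m(\delta-|x'-x|)$. Concavity gives
\[
|\nabla^+ w|(x) \leq \frac{\theta\delta^{1-d}m(\delta)}{\Phi(r)-\Phi(\delta)}.
\]
If we can take $r=\beta\delta$, the right side is at most $Cw(x)$. Otherwise, let $r$ be the distance to the nearest zero $z$ of $u$. The right side is then at most $\theta\beta^{d-1}Q(z)$. Thus $|\nabla^+ w| \leq \max\{Q-\gamma,Cw\}$ in $\{w>0\}$, which gives both required estimates.

(ii) For a large $r \geq \sqrt d$, let $u'$ be the maximum of $u(\cdot+q)$ over $q \in \Z^d \cap \overline B_{3r}$. If $\dist(x,\supp u)=r$, then \lref{spheres}(ii) gives $u'(x) \geq cr - L_0\sqrt d > 1$. We may therefore replace $u'$ by $\max\{u',1\}$ on $\supp u + \overline B_r$. The result $u''$ is an $L_0$-Lipschitz subsolution off $K' + \overline B_{3r}$. It is at least $1$ on every unit cube that meets $\supp u$.

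Let $w'(x) = \theta^{-1}\max_{\overline B_\delta(x)} u''$ and $r_0(x) = \dist(x,\supp u'')$. If $\delta/\beta \leq r_0(x)<\delta$, then \lref{spheres}(ii) for $u''$ gives
\[
|\nabla^+ w'|(x) = \theta^{-1}M'(\delta+) \geq \theta^{-1}Q(z)(r_0/\delta)^{d-1} \geq Q(x)+\gamma.
\]
It also gives $w'>\sigma$ on $\{r_0 = \delta/\beta\}$, for some $\sigma \in (0,1)$. Obtain $w$ by replacing $w'$ with $\max\{w',\sigma\}$ on $\{r_0 \leq \delta/\beta\}$.
\end{proof}

\section{Comparison Across Scales}\label{s.comparison}

\subsection{Statement}

We keep $\ep=1$ and return to the conventions of \sref{lattice}, with $\Gamma=\Z^d$. We say that $v$ \emph{cannot be lowered} in $\Omega$ if $v$ is the only function that equals $v$ off $\Omega$ and is locally the minimum of $v$ and finitely many supersolutions. We define \emph{cannot be raised} in the same way, using maxima and subsolutions.

Fix a bounded open set $D$ and numbers $\eta>0$ and $\tau \in (0,1)$. Let $h^\pm \to \infty$, let $u^+ \in C(h^+\overline D)$ and $u^- \in C_c(\R^d)$ be non-negative, and put $\bar u^\pm(x) = u^\pm(h^\pm x)/h^\pm$. Assume that $\bar u^+ \to u_\infty$ uniformly on $\overline D$, and that $\supp \bar u^-$ converges to a compact set $W$ with $W + \overline B_{2\eta} \subseteq D$. Let
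\[
Z = \{x \in \overline D : u_\infty(x)=0\}, \qquad Y = W - Z, \qquad N = D \cap (Z+B_{2\eta}),
\]
where $W-Z$ is the set of differences.

\begin{theorem}\label{t.comparison}
Suppose that $u^+$ is superharmonic in $h^+D \cap \{u^+>0\}$, that $u^-$ is subharmonic in $h^-N$, and that
\begin{equation}\label{e.order}
\bar u^-(\cdot+y) \leq \tau u_\infty \mbox{ on } \overline D \quad \mbox{for every fixed } y \in B_\eta \setminus Y.
\end{equation}
Suppose also that one of the following holds, with fixed profile constants.
\begin{enumerate}
\item[(A)] $u^+$ is an upper profile in $h^+N$, and $u^-$ cannot be lowered in $h^-N$.
\item[(R)] $u^-$ is a lower profile in $h^-N$, and $u^+$ cannot be raised in $h^+N$.
\end{enumerate}
If $W \cap Z = \emptyset$, then $\dist(W,Z) \geq \eta$.
\end{theorem}

For the rest of the section we assume, for contradiction, that $0 \notin Y$ and $Y \cap B_\eta \neq \emptyset$. Note that \eref{order} with $y=0$ bounds $\bar u^-$.

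By \lref{contact}, there are fixed $y_0 \in Y$, $A,\eta'>0$, and a unit vector $\nu$ such that $B_{2\eta'}(y_0) \subseteq B_\eta$ and \eref{cylinder} holds on $Y \cap B_{2\eta'}(y_0)$. Call $(p^+,p^-) \in Z \times W$ a \emph{contact} if $y = p^- - p^+$ lies in $(y_0+V_0(\nu)) \cap B_{\eta'}(y_0)$. Every contact has $B_\eta(p^\pm) \subseteq N$. By \eref{cylinder}, there is a fixed $r_* \in (0,\eta/8)$, the same for all contacts, such that $B_{2r_*}(y-2r_*\nu)$ misses $Y$. Hence
\begin{equation}\label{e.tangent}
u_\infty>0 \mbox{ on } B_{2r_*}(p^+ + 2r_*\nu) \quad \mbox{and} \quad W \cap B_{2r_*}(p^- - 2r_*\nu) = \emptyset.
\end{equation}

\subsection{Slopes at a contact}

The factor $\tau$ separates the slopes of $u^+$ and $u^-$. Tangent balls carry this separation down to the unit scale.

\begin{lemma}\label{l.slopes}
There are fixed $0<s_0 \leq s_1$ such that every contact has an $s \in [s_0,s_1]$ with the following property. Let $x^\pm/h^\pm \to p^\pm$, let $\nu^\pm \to \nu$ be unit vectors, and define $B^\pm$ by \eref{balls}. Fix $r>0$ and $a \in \R$, and let $z$ be bounded.
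\begin{enumerate}
\item[(i)] If $u^+>0$ on $B^+(r,a)$, then $u^+(x^+ + z) \geq s(z \cdot \nu + a) - o(1)$.
\item[(ii)] If $u^-=0$ on $B^-(r,a)$, then $u^-(x^- + z) \leq \tau s(z \cdot \nu - a)_+ + o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Step 1. Let $u^*(p)$ be the supremum of $\lim \bar u^-(p_n)$ over $p_n \to p$. We find $s$ such that, as $\xi \to 0$,
\begin{equation}\label{e.macro}
u_\infty(p^+ + \xi) \geq s\,\xi \cdot \nu - o(|\xi|) \quad \mbox{and} \quad u^*(p^- + \xi) \leq \tau s(\xi \cdot \nu)_+ + o(|\xi|).
\end{equation}
Let $P$ be the Poisson integral of $u_\infty$ in $B = B_{r_*}(p^+ + r_*\nu)$. By \eref{tangent}, $u_\infty$ is superharmonic in $B$, so $P \leq u_\infty$. Since $y$ is a limit of points of $B_\eta \setminus Y$, \eref{order} gives $\bar u^-(\cdot+y) \leq \tau u_\infty + o(1)$ on $\overline B$. By subharmonicity, $u^*(\cdot+y) \leq \tau P$ in $B$.

By the Poisson formula, $P(p^+ + \xi)/(\xi \cdot \nu)$ has the non-tangential limit
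\[
s' = c_d\int_{\partial B} |p^+ - \zeta|^{-d}u_\infty(\zeta)\,d\zeta \in (0,\infty].
\]
Here we use dominated convergence if the integral is finite and Fatou's lemma if it is not. By \eref{tangent}, a definite portion of $\partial B$ is at distance at least $r_*$ from $Z$. So $s' \geq s_0$ for some $s_0>0$ independent of the contact.

A radial barrier outside $B_{r_*}(p^- - r_*\nu)$ gives $u^*(p^- + \xi) \leq \tau s_1(\xi \cdot \nu)_+ + O(|\xi|^2)$, with $s_1 \geq s_0$ independent of the contact. This bound and $u_\infty \geq 0$ control the directions outside the non-tangential cones. Thus \eref{macro} holds with $s = \min\{s',s_1\}$.

Step 2. The balls $B^\pm(r,a)$ shrink as $r$ decreases, so we may take $r$ as small as we like. Fix $\beta \in (0,1)$. In case (i), \eref{macro} gives $u^+ \geq (s\beta r - o(r))h^+$ on the concentric ball of radius $(1-\beta)rh^+$. Comparison with a radial harmonic function in the annulus gives (i) with $(1-\beta)^{d-1}(s - o(r)/(\beta r))$ in place of $s$. In case (ii), \eref{macro} gives $u^- \leq (\tau s\beta r + o(r))h^-$ on the concentric sphere of radius $(1+\beta)rh^-$. Comparison gives (ii) with $(1+\beta)^{d-1}(\tau s + o(r)/(\beta r))$ in place of $\tau s$. Send $r \to 0$ and then $\beta \to 0$.
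\end{proof}

\subsection{Discretization}

We now encode $u^\pm$ as a system. The construction depends on a fixed large integer $H$, chosen at the end of the proof. Let $w$ be whichever of $u^\pm$ is the profile.

Fix $\kappa<\sigma/(8d)$ with $1/\kappa$ a positive integer. Divide $[0,1]^d$ into equal closed subcubes $\square$. Take them so small that $w$ oscillates by at most $\kappa$ on any cube of that size which lies in the domain of the profile and meets $\{w \leq H+1\}$. The states are the couples $(\square,\ell)$ with $\ell \in \kappa\Z \cap [0,H]$. Let $X^\pm$ consist of the $(x,(\square,\ell))$ with $x \in \Z^d$ and $x+[0,1]^d \subseteq h^\pm D$ that satisfy the corresponding inequality below.
\[
\begin{array}{c|cc}
 & X^+ & X^- \\ \hline
\mbox{(A)} & \max_{x+\square} u^+ \leq \ell + \sigma/2 & \max_{x+\square} u^- > \ell \\
\mbox{(R)} & \min_{x+\square} u^+ \leq \ell & \min_{x+\square} u^- > \ell + \sigma/2
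\end{array}
\]
Every pair has $p^+ \in Z$ and $p^- \in W$, so every gap lies in $Y$.

\begin{lemma}\label{l.pairing}
There is a fixed $\rho$, independent of $H$, such that the following holds when $H$ is large. If $u^+(z^+)=0$, $u^-(z^-)>0$, and both limits $\lim z^\pm/h^\pm$ lie in $N$, then some pair has $|x^\pm - z^\pm| \leq \rho$. Moreover, $y_0$ is the gap of a pair.
\end{lemma}

\begin{proof}
In case (R), choose $x^+$ and $\square$ with $z^+ \in x^+ + \square$, take $\ell=0$, and let $x^- + [0,1]^d$ be a cube near $z^-$ on which $u^- \geq 1$.

In case (A), the Lipschitz bound gives a fixed integer $\ell$, independent of $H$, such that $u^+ \leq \ell$ on a unit lattice cube containing $z^+$. Let $b$ vanish on $B_r(z^-)$ and be radial and harmonic outside, with slope $\min Q$ on $\partial B_r(z^-)$. If $u^-<b$ on $\partial B_{2r}(z^-)$, then we could lower $u^-$ at $z^-$. Hence $u^- \geq cr$ somewhere on that sphere. Fix $r$ with $cr>\ell$, and let $x^- + \square$ contain such a point.

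Finally, write $y_0 = p^- - p^+$ for a contact. The point $p^-$ is a limit of points of $\{\bar u^->0\}$. The point $p^+$ is a limit of zeros of $\bar u^+$. Indeed, otherwise $u_\infty$ would be superharmonic near its zero $p^+$, and so it would vanish near $p^+$, contrary to \eref{tangent}.
\end{proof}

Next, fix $R \geq 2\sqrt d$ so large that the harmonic polynomial
\[
b(z) = 1 + 4R^{-2}\big(d(z \cdot \nu)^2 - |z|^2\big)
\]
satisfies $\kappa|\nabla b| \leq \gamma$ in $B_R$ and
\begin{equation}\label{e.saddle}
b \geq 0 \mbox{ on } [0,1]^d, \qquad b \leq -2 \mbox{ on } \{R-1 \leq |z| \leq R,\ |z \cdot \nu| \leq H\}.
\end{equation}
Note that $|b| \leq 4d$ on $\overline B_R$. The range of our system is $2R$. Call a pair \emph{good} if $\overline B_{2R}(x^\pm) \subseteq h^\pm N$ and, for all $|z| \leq R$,
\begin{equation}\label{e.good}
u^-(x^- + z) > (u^+(x^+ + z)-1)_+ \quad \Longrightarrow \quad |z \cdot \nu| \leq H \mbox{ and } u^-(x^- + z) \leq H.
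\end{equation}

\begin{lemma}\label{l.rank}
There is a rank on $X^-$ in case \textup{(A)}, and on $X^+$ in case \textup{(R)}, for which no good pair is stuck.
\end{lemma}

\begin{proof}
Step 1. We work with a single $n$. Let $X$ be the set to be ranked. It is enough to show that every non-empty $X' \subseteq X$ has an element $\alpha$ with the following property: each good pair containing $\alpha$ has a neighbor whose $X$-element is not in $X'$. Indeed, we can then remove such elements one at a time, starting from $X'=X$, and rank them in order of removal.

Suppose this fails for some $X'$. For each $\alpha \in X'$, choose a good pair $(x_\alpha^+,x_\alpha^-,(\square_\alpha,\ell_\alpha))$ containing $\alpha$, all of whose neighbors have their $X$-element in $X'$. We use these pairs to glue bent pieces of the profile into the other function.

Step 2. In case (A), define
\[
\phi_\alpha(x_\alpha^- + z) = \big(u^+(x_\alpha^+ + z) - \sigma/2 - \kappa b(z)\big)_+ \quad \mbox{for } |z| \leq R.
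\]
By \lref{bend} and periodicity, $\phi_\alpha$ is a supersolution in $B_R(x_\alpha^-)$. By \eref{saddle} and the definition of $X^+$,
\begin{equation}\label{e.center}
\phi_\alpha \leq \ell_\alpha \quad \mbox{on } x_\alpha^- + \square_\alpha.
\end{equation}
Let $f$ be the minimum of $u^-$ and all the $\phi_\alpha$, each on its own ball.

Suppose $R-1 \leq |z| \leq R$ and $\phi_\alpha(x)<u^-(x)$ at $x = x_\alpha^- + z$. By \eref{good} and \eref{saddle}, $b(z) \leq -2$ and $\phi_\alpha(x)<H$. Choose $\ell \in \kappa\Z$ with $\ell \leq \phi_\alpha(x)<\ell+\kappa$, and choose $c \in \Z^d$ and $\square$ with $z \in c+\square$. Then $u^-(x)>\ell$ and
\[
u^+(x_\alpha^+ + z) \leq \phi_\alpha(x) + \sigma/2 - 2\kappa < \ell + \sigma/2 - \kappa.
\]
By the oscillation bound, $(x_\alpha^+ + c,x_\alpha^- + c,(\square,\ell))$ is a neighbor of the chosen pair. Its $X$-element $\alpha'$ lies in $X'$, and \eref{center} gives $\phi_{\alpha'}(x) \leq \ell \leq \phi_\alpha(x)$. Moreover, $|x - x_{\alpha'}^-| \leq \sqrt d < R-1$.

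It follows that $f$ is unchanged if all the balls are shrunk to radius $R-1$. Hence $f$ is locally the minimum of $u^-$ and finitely many supersolutions, and it equals $u^-$ off $h^-N$. Therefore $f=u^-$. This contradicts \eref{center} and the definition of $X^-$.

Step 3. In case (R), define the subsolutions
\[
\phi_\alpha(x_\alpha^+ + z) = \big(u^-(x_\alpha^- + z) - \sigma/2 + \kappa b(z)\big)_+ \quad \mbox{for } |z| \leq R,
\]
so that $\phi_\alpha>\ell_\alpha$ on $x_\alpha^+ + \square_\alpha$. Let $f$ be the maximum of $u^+$ and the $\phi_\alpha$. Suppose $R-1 \leq |z| \leq R$ and $\phi_\alpha(x)>u^+(x)$ at $x = x_\alpha^+ + z$. By \eref{good}, $b(z) \leq -2$ and $0<\phi_\alpha(x) \leq u^-(x_\alpha^- + z) \leq H$. Choose $\ell \in \kappa\Z$ with $\ell-\kappa<\phi_\alpha(x) \leq \ell$. Then $u^+(x) \leq \ell$ and $u^-(x_\alpha^- + z)>\ell+\sigma/2+\kappa$. As before, we obtain a neighbor, and so an $\alpha' \in X'$ with $x \in x_{\alpha'}^+ + \square_{\alpha'}$ and $\phi_{\alpha'}(x)>\ell \geq \phi_\alpha(x)$. Thus $f$ is locally the maximum of $u^+$ and finitely many subsolutions, and so $f=u^+$. This contradicts the definition of $X^+$.
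\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of \tref{comparison}]
Equip the system with the rank from \lref{rank}. By \lref{pairing} and the choice of $y_0$, \tref{stuck} gives a stuck pair $(x^+,x^-,(\square,\ell))$ whose positions form a contact. We show that this pair is good if $H$ is large enough, which is a contradiction.

Fix a small $r>0$, and let $s$ be given by \lref{slopes}. There are $z^\pm \in [0,1]^d$ with
\begin{equation}\label{e.cell}
u^+(x^+ + z^+) \leq \ell+1 \quad \mbox{and} \quad u^-(x^- + z^-)>\ell \geq 0.
\end{equation}
By \lref{pairing} and the last assertion of \tref{stuck}, for every fixed $a$,
\[
u^+>0 \mbox{ on } B^+(r,a) \quad \mbox{or} \quad u^-=0 \mbox{ on } B^-(r,-a-2\rho-2).
\]
The second alternative fails for very negative $a$, by \eref{cell}. The first fails for large $a$, by \eref{cell} and \lref{slopes}(i). So there is a fixed integer $a$ such that the first alternative holds for $a$ and the second holds for $a+1$. Let $C_1 = 2\rho+3$ and write $\zeta = z \cdot \nu + a$. For $|z| \leq R$, \lref{slopes} gives
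\[
u^+(x^+ + z) \geq s\zeta - 1 \quad \mbox{and} \quad u^-(x^- + z) \leq \tau s(\zeta+C_1)_+ + 1.
\]
Moreover, $u^-(x^- + z)=0$ if $\zeta \leq -C_1-1$.

Inserting these bounds in \eref{cell} gives $a \geq -C_1-1-\sqrt d$ and
\[
s(a-\sqrt d) \leq \tau s(a+\sqrt d+C_1+1) + 3.
\]
In the same way, the premise of \eref{good} gives $\zeta \geq -C_1-1$ and $s\zeta \leq \tau s(\zeta+C_1+1)+3$. Since $\tau<1$ and $s \geq s_0$, both $|a|$ and $|\zeta|$ are then at most a constant $C_2$ depending only on $d$, $\tau$, $s_0$, and $\rho$. So the premise of \eref{good} implies
\[
|z \cdot \nu| \leq 2C_2 \quad \mbox{and} \quad u^-(x^- + z) \leq s_1(C_1+C_2)+1.
\]
Neither bound depends on $H$. If $H$ was chosen larger than both, the pair is good.
\end{proof}

\section{Scaling Limit}\label{s.scaling}

\subsection{Recovery sequences}

We now transfer supersolutions and subsolutions from one sequence of scales to all small scales. In each case we solve an extremal problem with an artificial constraint on the free boundary, and we use \tref{comparison} to show that the constraint is not reached. The \emph{blow-up} of $v$ at scale $h$ is $hv(\cdot/h)$. It converts \eref{fb} with $\ep=1/h$ into \eref{fb} with $\ep=1$.

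\begin{theorem}\label{t.superrecovery}
Let $u \in \mathcal S(U)$, let $U' \Subset U$ be open, and let $\psi \in C_c(U' \cap \{u>0\})$ satisfy $0 \leq \psi \leq \theta^2 u$ for some $\theta \in (0,1)$. For all small $\ep$, there is a supersolution $v$ of \eref{fb} in $U'$ with $\psi \leq v \leq u$. Moreover, $\{v>0\}$ lies in a compact subset of $\{u>0\}$ that does not depend on $\ep$.
\end{theorem}

\begin{proof}
We may assume $\psi \neq 0$. Fix an open $D$ with $U' \Subset D \Subset U$ and a $\tau \in (\theta,1)$. Let $u_\infty = \theta u$ and $Z = \overline D \cap \{u=0\}$. Choose $\eta>0$ so that $U' + B_{4\eta} \subseteq D$, $\dist(\supp\psi,Z)>2\eta$, and $\psi(\cdot+y) \leq \tau u_\infty$ on $\overline D$ for $|y|<\eta$. The set
\[
O = \{x \in D : \dist(x,Z)>\eta/2 \mbox{ and } \dist(x,\partial D)>3\eta\}
\]
contains $\supp\psi$ and satisfies an exterior ball condition. Let $v$ be given by \lref{perron}(i), with $\underline f = \psi$ and with $\overline f$ a large multiple of the torsion function of $O$. Since $u$ is superharmonic in $O$, we have $v \leq u$ in $U'$. It remains to show that $v$ is a supersolution in $U'$ for small $\ep$.

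Suppose this fails along a sequence $\ep = 1/h^- \to 0$. Let $u^-$ be the blow-up of $v$ at scale $h^-$, and let $W \subseteq \overline O$ be the limit of $\supp v$. Since $N$ misses $\supp\psi$, the function $u^-$ is subharmonic and cannot be lowered in $h^-N$. Near $\overline D$, the function $u$ is a uniform limit of supersolutions along some sequence $\ep = 1/h^+$. Apply \lref{profiles}(i) to their blow-ups to obtain upper profiles $u^+$ with $\bar u^+ \to u_\infty$.

If $y \in B_\eta \setminus Y$, then $u_\infty(\cdot-y)$ is positive, and hence superharmonic, near $W$. Since $v$ is harmonic in $\{v>\psi\}$, the maximum principle gives \eref{order}. Case (A) of \tref{comparison} now gives $\dist(W,Z) \geq \eta$. So $v$ vanishes near $U' \setminus O$ and is a supersolution in $U'$, which is a contradiction.
\end{proof}

\begin{theorem}\label{t.subrecovery}
Let $\ep_n \to 0$. Let $u_n \in C_c(\R^d)$ be uniformly Lipschitz subsolutions of \eref{fb} off $K$ with $\ep=\ep_n$, equal to $t>0$ on $K$, whose supports converge to a compact set $W$. Let $t'>t$ and let $G \supseteq W$ be open. There is a $c>0$ such that, for all small $\ep$, some subsolution $v \in C_c(\R^d)$ of \eref{fb} off $K$ satisfies $v \leq t'$, $v \geq c$ on $W$, and $v=0$ off $G$.
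\end{theorem}

\begin{proof}
We may assume $G$ is bounded and smooth. Fix $\theta,\tau \in (0,1)$ with $t<\theta\tau t'$, and a collar $b$ of height $t'$ supported in $G$. Choose $\eta>0$ so that $W + \overline B_{4\eta} \subseteq G$ and $\theta\tau b>t$ on $K + \overline B_{3\eta}$. Let $D = W + B_{3\eta}$, and choose a smooth open set $G'$ with $W \subseteq G' \subseteq W + B_{\eta/2}$.

Let $\overline f$ be $t'$ times the capacitary potential of $K$ in $G$. Let $\underline f$ be the maximum of $b$ and $t'$ times the capacitary potential of $K$ in $G'$. Both are Lipschitz. By the maximum principle, $u_n \leq t$ and every component of $\{u_n>0\}$ meets $K$. Hence every component of $G'$ that meets $W$ also meets $K$, and so $\underline f \geq c>0$ on $W$. Let $v$ be given by \lref{perron}(ii) with $O = \R^d \setminus \overline{G'}$. It is enough to show that $v>0$ on $\overline{G'}$ for small $\ep$.

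Suppose this fails along a sequence $\ep = 1/h^+ \to 0$. Let $u^+$ be the blow-up of $v$ at scale $h^+$. By the Lipschitz bound, $v$ converges uniformly to some $u_\infty \geq \underline f$. Thus $Z$ misses $W$ and $\dist(N,K) \geq \eta$. Any raising of $v$ in $N$ is subharmonic off $K$ and vanishes off $G$, so it stays below $\overline f$. Hence $u^+$ cannot be raised in $h^+N$.

Apply \lref{profiles}(ii) to the blow-ups of $u_n$ at scale $h^- = 1/\ep_n$. This gives lower profiles $u^-$ in $h^-N$ with $\bar u^- \leq t/\theta$ and $\supp\bar u^- \to W$. Let $y \in B_\eta \setminus Y$. Then \eref{order} holds on $K + \overline B_{3\eta}$ by the choice of $\eta$. Elsewhere $\bar u^-(\cdot+y)$ is subharmonic, and $u_\infty$ is superharmonic near its support, so \eref{order} holds everywhere. Case (R) of \tref{comparison} gives $u_\infty>0$ on $W + B_\eta \supseteq \overline{G'}$, which is a contradiction.
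\end{proof}

\subsection{Convergence}

The recovery theorems order the subsequential limits at different heights, even when the subsequences are different.

\begin{lemma}\label{l.order}
Let $0<\lambda<\lambda'$ and $\ep_n,\ep_n' \to 0$. Suppose that $u^{\ep_n}[\lambda t] \to u$ and $u^{\ep_n'}[\lambda' t] \to u'$ uniformly, and that $\supp u^{\ep_n}[\lambda t] \to W$. Then $W \subseteq \{u'>0\}$ and $u \leq u'$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by the maximum principle. We prove the first by induction on $m$. Let $f_n$ and $f_n'$ be the states that precede $u^{\ep_n}[\lambda t]$ and $u^{\ep_n'}[\lambda' t]$. Along a subsequence, $\supp f_n \to W_0$ and $f_n' \to f'$. By induction, $W_0 \subseteq \{f'>0\}$. When $m=1$, the set $W_0$ is empty.

Suppose $t_m \geq t_{m-1}$. Then $u' \in \mathcal S(\R^d)$, and $u' \geq f'$ is positive on $W_0 \cup K$. Apply \tref{superrecovery} in a ball containing $\supp u'$, with $\theta^2 = \lambda/\lambda'$ and with $\psi = \theta^2u'$ near $W_0 \cup K$. For $\ep=\ep_n$ and $n$ large, extension by zero gives a supersolution $v$ in $\R^d$. It is at least $\lambda t_m$ on $K$ and positive on $\supp f_n$. The maximum principle gives $v \geq f_n$, and so $u^{\ep_n}[\lambda t] \leq v$. Since $v$ is supported in a fixed compact subset of $\{u'>0\}$, the assertion follows.

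Suppose $t_m<t_{m-1}$. Then $W \subseteq W_0$. Apply \tref{subrecovery} to $u^{\ep_n}[\lambda t]$, with $t' = \lambda' t_m$ and $W \subseteq G \Subset \{f'>0\}$. For $\ep=\ep_n'$ and $n$ large, we obtain a subsolution $v \leq \lambda' t_m$ supported in $\{f_n'>0\}$. The maximum principle gives $v \leq f_n'$, and so $v \leq u^{\ep_n'}[\lambda' t]$. Hence $u' \geq c$ on $W$.
\end{proof}

\begin{proof}[Proof of \tref{main}]
To treat the functions and their supports together, let
\[
\Theta^\ep_\lambda = u^\ep[\lambda t] - \dist(\cdot,\supp u^\ep[\lambda t]).
\]
By \lref{states}, these functions are Lipschitz, uniformly in $\ep$. Let $\underline\Theta_\lambda$ and $\overline\Theta_\lambda$ be their lower and upper limits as $\ep \to 0$. By compactness and \lref{order},
\[
\underline\Theta_\lambda \leq \overline\Theta_\lambda \leq \underline\Theta_{\lambda'} \quad \mbox{for } \lambda<\lambda'.
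\]
Let $\Lambda$ be the set of $\lambda$ at which one of the monotone functions $\lambda \mapsto \underline\Theta_\lambda(x)$, $x \in \mathbb Q^d$, is discontinuous. This set is countable. For $\lambda \notin \Lambda$, we get $\underline\Theta_\lambda = \overline\Theta_\lambda$. Taking positive and negative parts shows that $u^\ep[\lambda t]$ converges uniformly to some $u_\lambda$ and that its support converges to some $W_\lambda \supseteq \supp u_\lambda$. As $\lambda' \uparrow \lambda$ outside $\Lambda$, we have $W_{\lambda'} \to W_\lambda$ by continuity, and $W_{\lambda'} \subseteq \{u_\lambda>0\}$ by \lref{order}. Thus $W_\lambda = \supp u_\lambda$.

Now let $K$ be star-shaped about the origin and let $\beta>1$. The function $\beta u^\ep[\lambda t](\cdot/\beta)$ is the state for the period $\beta\ep$, the heights $\beta\lambda t$, and the set $\beta K \supseteq K$. Monotonicity in $K$ gives
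\[
\underline\Theta_\lambda(x) \leq \underline\Theta_{\beta\lambda}(x) \leq \beta\,\underline\Theta_\lambda(x/\beta)
\]
for all $\lambda$ and $x$. Replacing $(\lambda,x)$ by $(\lambda/\beta,\beta x)$ also gives $\underline\Theta_{\lambda/\beta}(x) \geq \beta^{-1}\underline\Theta_\lambda(\beta x)$. Sending $\beta \to 1$ shows that $\Lambda$ is empty.
\end{proof}

\begin{proof}[Proof of \tref{class}]
Choose an open $U''$ with $U' \Subset U'' \Subset U$. On $U'$, the function $u$ is a uniform limit of functions $\psi$ to which \tref{superrecovery} applies in $U''$. A diagonal choice gives $v^\ep$, with $v^\ep=0$ for large $\ep$.

Let $m=1$ and $\lambda \notin \Lambda$. Then $u_\lambda \in \mathcal S(\R^d)$ and $u_\lambda = \lambda t_1$ on $K$. Suppose $f \in \mathcal S(\R^d)$ is at least $\lambda t_1$ on $K$, and let $\lambda'<\lambda$ lie outside $\Lambda$. In a large ball, the supersolutions approximating $f$ eventually exceed $\lambda' t_1$ on $K$. Their minima with $u^\ep[\lambda' t]$, extended by zero, are competitors for $u^\ep[\lambda' t]$. Hence $f \geq u_{\lambda'}$, and we conclude by sending $\lambda' \uparrow \lambda$.
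\end{proof}

\end{document}
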